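# Beilinson's Extensions for the Motives of Orthogonal Modular Varieties

Claude

*Autonomous unpublished manuscript*

**Contents**

1\. Introduction
2\. Preliminaries

*Part 1. Theta Lifts to Higher Coherent Cohomology*

3\. A Cocycle in the Fock Model
4\. Theta Series with Values in the Deligne Complex
5\. Injectivity of the Theta Lift
6\. The Theta Lift at the Boundary

*Part 2. Extensions of Modular Motives*

7\. A Cube of Modular Varieties
8\. Surjectivity of the Regulator
9\. Tensor Products of Motives of Cusp Forms

## 1. Introduction

Suppose that $M$ is an effective pure motive over $\mathbb Q$ of weight $w$ and that $d\ge w+2$. Beilinson's conjectures [Be] predict that the regulator

$$
\operatorname{Ext}^1_{\mathsf{MM}}(\mathbb Q,M(d))\otimes\mathbb R\longrightarrow
\operatorname{Ext}^1_{\mathsf{MHS}_{\mathbb R}}(\mathbb R,M(d))^{\overline{\mathcal F}_\infty}
\tag{1.1}
$$

is an isomorphism. Here $\mathsf{MM}$ is the category of mixed motives over $\mathbb Q$, for which we take Nori's category. The dimension of the target is the expected order of vanishing of $L(M,s)$ at $s=w+1-d$. Surjectivity is the existence half of the conjecture: it says that this many independent extensions come from algebraic geometry.

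For the motive $M_f$ of a cusp form, the extensions are cup products of two Eisenstein classes [Be, DS]. Hain [H1, §§17–19], using computations of Brown and Terasoma, shows that such products turn cusp forms into relations in the Eisenstein quotient of the relative completion of $\mathrm{SL}_2(\mathbb Z)$. The weight graded quotients of the full completion also contain tensor products of the $M_f$. Brown [Br] and Hain [H2, §1] ask for the extensions attached to these.

The first case is $M_f\otimes M_g$, where $f$ and $g$ have weights $k_1$ and $k_2$. The Rankin–Eisenstein classes [Be, BCh, KLZ] exist only for $d\le k_1+k_2-2$, where one class is expected. In every larger twist two classes are expected, and that construction gives none. The Eisenstein constructions for Hilbert modular surfaces [Ki] and Siegel threefolds [Le] are likewise confined to rank one.

In this paper we construct the extensions, with no restriction on their number, for the motives of orthogonal modular varieties. Let $X$ be the Shimura variety of a rational quadratic space of signature $(p,2)$ and let $\mathbb W_\lambda$ be the local system of highest weight $\lambda$. Let $M$ be a tempered cuspidal quotient of $H^p(X,\mathbb W_\lambda)(-\lambda_1)$. It has weight $w=p+2\lambda_1$. Our main result, Theorem 8.3, is that

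> *the regulator (1.1) is surjective for every $p\ge1$, every $\lambda$ and every $d\ge w+2$.*

The case $p=2$ contains $M_f\otimes M_g$ and $\operatorname{Sym}^2M_f$ for newforms with trivial character, of all weights and levels (Corollary 9.1). For example, if $\Delta$ is the cusp form of weight 12, then for every $d\ge24$ there are two extensions of $\mathbb Q$ by $M_\Delta\otimes M_\Delta(d)$ with independent regulators. Asai motives of Hilbert modular forms over real quadratic fields, and spin motives of Siegel modular forms of genus 2, are also covered.

The extensions are found in a relative cohomology group. In Section 7 we place $X$ at one corner of a cube of much larger modular varieties. We choose local systems on the other corners that have no cohomology below degree $2n$, where $n=d-\lambda_1$. A combination of special cycles of codimension $n$ on the largest variety whose class vanishes on every face then determines an extension of $\mathbb Q(-n)$ by $H^p(X,\mathbb W_\lambda)$.

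The work lies in showing that there are enough such combinations. In Part 1 we extend the theta series of Kudla, Millson and Funke to a cocycle with values in the Deligne complex. It lifts a linear form $\eta$ on the target of the regulator to a harmonic form of type $(0,2n-p-1)$ on the Siegel modular variety of genus $n$. We show that this form is non-zero and has no primitive of small exponential growth. In Part 2 we show that if $\eta$ annihilated the regulators of all our extensions, the cube would supply such a primitive.

We do not prove that (1.1) is injective, and we do not compare a determinant of regulators with an $L$-value. We also do not show that our extensions come from $K$-theory or that they occur in the relative completion of a modular group. The twist $d=w+1$, and products of three or more $M_f$, are not treated.

Several of the ideas have antecedents. The first step of our cocycle is the exactness statement by which Kudla and Millson [KM] and Funke and Millson [FM] prove that their series are holomorphic. Versions of it involving $dd^c$ are due to Bruinier and Funke [BF] and to Garcia and Sankaran [GS]. Enlarging the quadratic space and dividing by a definite theta series is the embedding trick, as used in [YZZ]. Section 5 is modelled on non-vanishing arguments in the stable range [Li]. Links between motivic cohomology and higher coherent cohomology are conjectured by Horawa and Prasanna [HP]. Ma [Ma] builds higher Chow cycles on orthogonal modular varieties from Borcherds products and proposes them as an approach to Beilinson's conjectures. A'Campo, Bekki and Horawa [ABH] give examples of rank two, at the near-central point, for squares of genus 2 curves.

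### 1.1. Notation and conventions

The complex of smooth forms on $X(\mathbb C)$ with coefficients in a variation of Hodge structure $\mathbb W$ is $E^\bullet(X,\mathbb W)$. No growth condition is imposed. It carries the $C^\infty$ topology and the total Hodge filtrations $F^\bullet$ and $\overline F{}^\bullet$. Real Frobenius is denoted by $\mathcal F_\infty$, and its composite with conjugation of coefficients by $\overline{\mathcal F}_\infty$. A sign $\pm$ depends only on the degrees and indices in the formula where it occurs.

## 2. Preliminaries

### 2.1. Motives and the regulator

Motives are Nori motives over $\mathbb Q$ with rational coefficients [HM]. Suppose that $F^nM_{\mathbb C}=0$. In an extension of $\mathbb Q(-n)$ by $M$, the generator of the quotient has unique lifts $e'\in F^n$ and $e''\in\overline F{}^n$. The *regulator* of the extension is $e'-e''$. It lies in

$$
M^{(n)}:=\{x\in M_{\mathbb C}:\mathcal F_\infty x=(-1)^{n-1}x\}.
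$$

Up to a non-zero constant this is Beilinson's regulator for $M(n)$, and $M^{(n)}$ is the complexification of its target. So the regulator is surjective exactly when its values span $M^{(n)}$ over $\mathbb C$.

We use motivic local systems and their six operations [IM, Te, Tu]. For a commutative cube of smooth varieties over $\mathbb Q$ equipped with pure motivic local systems, the cohomology of the total complex is a motive. Its Hodge filtration is computed by the logarithmic de Rham complexes of compatible good compactifications. In particular, a class in $F^n$ is represented by a cocycle in $F^n$ of the total complex of smooth forms.

### 2.2. Orthogonal modular varieties

Let $V$ be a quadratic space over $\mathbb Q$ of signature $(p,2)$, where $p\ge1$. Set $m=p+2$, $G=\mathrm{SO}(V)$ and $K_\infty=\mathrm S(\mathrm O(p)\times\mathrm O(2))$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the complexified Cartan decomposition. Let $D=G(\mathbb R)/K_\infty^0$ be the space of oriented negative planes. For a neat compact open subgroup $K$ of $G(\mathbb A_f)$, the quotient

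$$
X(\mathbb C)=G(\mathbb Q)\backslash \big(D\times G(\mathbb A_f)/K\big)
$$

has a canonical model $X$ over $\mathbb Q$. Real Frobenius reverses the orientation of the plane [MS].

Each rational representation of $G$ defines a variation of Hodge structure of weight 0 over $X$. These variations, and the maps between them that come from maps of representations, are motivic. Indeed, over a finite étale cover they are cut out of the cohomology of powers of the Kuga–Satake abelian scheme by Galois invariant Hodge classes. Such classes are motivated [An], and so are morphisms of Nori motives [Ar].

Fix a partition $\lambda$ with at most $m/2$ parts. Let $W_\lambda=S_{[\lambda]}V$ be the space of traceless tensors in the Schur module $S_\lambda V$. The corresponding variation $\mathbb W_\lambda$ has Hodge types $(a,-a)$ with $|a|\le\lambda_1$.

**Definition 2.1.** A *tempered cuspidal quotient* of $H^p(X,\mathbb W_\lambda)$ is a quotient motive $M$ with the following property. Every linear form on $M_{\mathbb C}$ is given by integration against a cuspidal harmonic $p$-form, with values in $\mathbb W_\lambda^*$, whose coefficients generate a sum of discrete series representations of $G(\mathbb R)$.

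By the trace map, $M$ remains a tempered cuspidal quotient when $K$ is made smaller. From now on we fix an integer $n$ and set $q$ as follows:

$$
n\ge m+\lambda_1,\qquad q=2n-p-1.
\tag{2.2}
$$

Note that $F^nE^\bullet(X,\mathbb W_\lambda)=0$.

### 2.3. Harmonic polynomials

Let $\mathcal O_V$ be the ring of polynomial functions on $V^n$, modulo the inner products of the $n$ vector arguments. As a representation of $\mathrm O(V)\times\mathrm{GL}_n$,

$$
\mathcal O_V=\bigoplus_\mu S_{[\mu]}V\otimes S_\mu(\mathbb Q^n).
$$

See [KV]. Fix a positive definite space $L$ over $\mathbb Q$ of dimension at least $4n+4$ and a non-zero linear form $f_L$ on $\Lambda^nL$. Extend $f_L$ by zero to the other summands of $\mathcal O_L$. The composite $\mathcal O_{V\oplus L}\to\mathcal O_V\otimes\mathcal O_L\to\mathcal O_V$ induces $\mathrm O(V)$-equivariant maps

$$
S_{[\mu+(1^n)]}(V\oplus L)\longrightarrow S_{[\mu]}V.
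\tag{2.3}
$$

The maps that remove two different copies of $L$ commute.

### 2.4. Cohomology in low degrees

**Proposition 2.4.** *Let $X'$ be an orthogonal modular variety of dimension $p'\ge4n+4$, and let $\mu$ be a partition with exactly $n$ non-zero parts. Then $H^j(X',\mathbb W_\mu)=0$ for $j<2n$, and $H^j(F^nE^\bullet(X',\mathbb W_\mu))\to H^j(X',\mathbb W_\mu)_{\mathbb C}$ is injective for $j\le2n$.*

*Proof.* The Baily–Borel boundary has dimension at most 1. So in degrees $<p'-1$ cohomology agrees with intersection cohomology. By [Lo, SS, BC], this is a sum of $(\mathfrak g,K)$-cohomology groups of unitary representations.

By Vogan and Zuckerman [VZ], a representation that contributes is attached to a point $x=(x_0,\dots,x_h)$ of a compact Cartan subalgebra. Here $h=\lfloor p'/2\rfloor$ and $x_0$ is the coordinate of $\mathfrak{so}(2)$. Its cohomology begins in degree $R$, the number of non-compact roots that are positive on $x$. Moreover, an extreme weight of $W_\mu$ vanishes on the semisimple part of the centralizer of $x$.

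If $x_0\ne0$, then for each $k\ge 1$ one of the roots $\pm e_0\pm e_k$ is positive on $x$, so $R\ge h\ge2n$. If $x_0=0$ and exactly $e$ of the $x_k$ are non-zero, then $R=2e$ and the centralizer contains $\mathfrak{so}(p'-2e,2)$. Since $\mu$ has $n$ parts, this forces $e\ge n$. This proves the first assertion.

The higher Koecher principle [La, §4.2] concerns an automorphic vector bundle and its canonical extension to a toroidal compactification. It says that their analytic cohomology groups agree in degrees $<c-1$, where $c\ge p'-1$ is the codimension of the Baily–Borel boundary. Apply it to the terms of $F^n$ of the logarithmic de Rham complex. It shows that in degrees $\le2n$ the hypercohomology of that complex is $H^j(F^nE^\bullet)$. This hypercohomology injects into $H^j$ because the Hodge spectral sequence degenerates [Sa]. ∎

### 2.5. The Siegel upper half space

Let $\mathfrak H$ be the Siegel upper half space of genus $n$, let $\Gamma=\mathrm{Mp}_{2n}(\mathbb Z)$, and let $\mathcal A$ be the orbifold $\Gamma\backslash\mathfrak H$. For $\tau\in\mathfrak H$ write

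$$
Y=\operatorname{Im}\tau=U\operatorname{diag}(y_1,\dots,y_n)\,{}^tU,
$$

with $U$ upper triangular unipotent, and set $y_{n+1}=1$. Fix an open Siegel set $\mathfrak S$ with $\Gamma\mathfrak S=\mathfrak H$. It is defined by bounding $U$, and by bounding each $y_a/y_{a+1}$ from below. We leave $\operatorname{Re}\tau$ unrestricted. All estimates are on $\mathfrak S$ and use invariant metrics.

Let $\mathcal E$ be the bundle of Siegel modular forms of weight $\det^{m/2}\otimes S_\lambda$. Set $\varrho=(\det Y)^{m/4}$. Since $m<n+1$, the function $\varrho$ is square integrable on the part of $\mathfrak S$ where $\operatorname{Re}\tau$ is bounded.

# Part 1. Theta Lifts to Higher Coherent Cohomology

## 3. A Cocycle in the Fock Model

The construction in this section does not use (2.2). It applies to every space of signature $(p,2)$.

### 3.1. The double complex

The products of a polynomial with the Gaussian of a base point of $D$ form the Harish-Chandra module of the Weil representation on $\mathcal S(V_{\mathbb R}^n)$. Its Fock model is

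$$
\mathcal P=\mathbb C[z_{\alpha a},u_a,v_a],\qquad 1\le\alpha\le p,\quad 1\le a\le n.
$$

The variables $z$ belong to the positive part of $V$. The variables $u$ and $v$ belong to the two isotropic lines of the complexified negative plane. Up to a character, $\mathrm{GL}_n$ acts on the rows of $z$ by its standard representation and on $u$ and $v$ by the dual.

After rescaling the variables, the formulas of [KM, §7] read as follows. The two halves of $\mathfrak p$ act by

$$
\sum_a(z_{\alpha a}u_a+\partial_{z_{\alpha a}}\partial_{v_a})\quad\text{and}\quad
\sum_a(z_{\alpha a}v_a+\partial_{z_{\alpha a}}\partial_{u_a}).
$$

Denote the dual forms, of types $(1,0)$ and $(0,1)$, by $\xi_\alpha$ and $\bar\xi_\alpha$. The antiholomorphic tangent space of $\mathfrak H$ acts by the operators

$$
\sum_\alpha\partial_{z_{\alpha a}}\partial_{z_{\alpha b}}+u_av_b+u_bv_a.
$$

Let $\kappa_{ab}=\kappa_{ba}$ be the basis of $(0,1)$-forms for which the Dolbeault operator $\bar\partial$ of $\mathfrak H$ is $\frac12\sum_{a,b}\kappa_{ab}$ times these operators. Write $\kappa(x,x')=\sum_{a,b}\kappa_{ab}x_ax'_b$.

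Choose coordinates $(w_{\alpha a},s_a,t_a)$ on $V_{\mathbb C}^n$ for which

$$
R=w\cdot z-\sum_a(s_a\partial_{u_a}+t_a\partial_{v_a}),\qquad w\cdot z=\sum_{\alpha,a} w_{\alpha a}z_{\alpha a},
$$

is $\mathfrak g$-invariant. The relations of $\mathcal O_V$ are then $w_a\cdot w_b+s_at_b+s_bt_a=0$. The flat connection on $\mathcal O_V$ is

$$
dt_a=\xi\cdot w_a,\qquad ds_a=\bar\xi\cdot w_a,\qquad dw_{\alpha a}=-\xi_\alpha s_a-\bar\xi_\alpha t_a.
$$

So $t$, $w$ and $s$ have Hodge types $(1,-1)$, $(0,0)$ and $(-1,1)$.

The space $\mathcal P\otimes\mathcal O_V\otimes\Lambda(\xi,\bar\xi,\kappa)$ carries $\bar\partial$ and the relative Lie algebra differential $d$ of $\mathfrak g$. The latter commutes with $R$.

### 3.2. The cocycle

Set $\zeta_a=\sum_\alpha z_{\alpha a}\xi_\alpha$ and $\bar\zeta_a=\sum_\alpha z_{\alpha a}\bar\xi_\alpha$. The Kudla–Millson form is

$$
\varphi=\zeta_1\cdots\zeta_n\,\bar\zeta_1\cdots\bar\zeta_n.
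$$

Let $\chi_a=\partial/\partial\zeta_a$ and $\bar\chi_a=\partial/\partial\bar\zeta_a$. These odd derivations are applied with the $\zeta_a$ and $\bar\zeta_a$ regarded as free variables, whose values are substituted afterwards. Define

$$
A=\kappa(u,\bar\chi),\quad B=\kappa(v,\chi),\quad C=\kappa(s,\bar\chi)+\kappa(t,\chi),\quad P=\kappa(\chi,\bar\chi),
$$

and

$$
\Phi'=e^Re^{C+A}\varphi,\qquad \Phi''=e^Re^{C+B}\varphi,\qquad
\Psi=e^RP\int_0^1e^{C+(1-\rho)A+\rho B}\varphi\,d\rho.
\tag{3.1}
$$

Each has finitely many terms in each degree of $\mathcal O_V$. The total degree of $\Phi'$ and $\Phi''$ is $2n$, and that of $\Psi$ is $2n-1$.

**Proposition 3.2.** *The forms (3.1) are $K_\infty^0$-invariant and have weight $\det^{m/2}$ for $\mathrm{GL}_n$. Moreover:*

1. *$\Phi'\in F^n$ and $\Phi''\in\overline F{}^n$;*
2. *$(d+\bar\partial)\Phi'=(d+\bar\partial)\Phi''=0$ and $(d+\bar\partial)\Psi=\Phi''-\Phi'$;*
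3. *the non-identity component of $K_\infty$ multiplies $\Psi$ by $(-1)^{n-1}$.*

*Proof.* The operators $R,A,B,C,P$ are invariant, and $\varphi$ has the stated equivariance. The operator $e^R$ multiplies by $e^{w\cdot z}$ and replaces $(u,v)$ by $(u-s,v-t)$. Hence

$$
\Phi'=e^{w\cdot z}e^{A+\kappa(t,\chi)}\varphi,\qquad
\Phi''=e^{w\cdot z}e^{B+\kappa(s,\bar\chi)}\varphi.
$$

Both $A$ and $\kappa(t,\chi)$ have Hodge type $(0,-1)$, and the other two exponents have type $(-1,0)$. This gives (1).

A reflection of the negative plane exchanges $A$ and $B$, fixes $C$ and $R$, negates $P$, and multiplies $\varphi$ by $(-1)^n$. Everything is $\mathrm O(p)$-invariant. This gives (3).

For (2), set $\Omega=\sum\xi_\alpha\bar\xi_\alpha$. On polynomials in $\zeta$ and $\bar\zeta$, the chain rule gives $\partial_{z_{\alpha a}}=\xi_\alpha\chi_a+\bar\xi_\alpha\bar\chi_a$. Therefore $d\varphi=0$, and the graded commutators with $d$ are

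$$
[d,\chi_a]=u_a,\quad[d,\bar\chi_a]=v_a,\quad[d,u_a]=-\Omega\chi_a,\quad[d,v_a]=\Omega\bar\chi_a.
$$

Conjugation by $e^R$ replaces $(\partial_z,u,v)$ by $(\partial_z+w,u+s,v+t)$. The terms quadratic in $(w,s,t)$ vanish in $\mathcal O_V$. So $e^{-R}\bar\partial e^R=S_0+S_1$, where

$$
S_0=\kappa(u,v)-\Omega P,\qquad
S_1=\kappa(\xi\cdot w,\chi)+\kappa(\bar\xi\cdot w,\bar\chi)+\kappa(s,v)+\kappa(t,u).
$$

The commutators above give

$$
[d,A]=[d,B]=-S_0,\qquad[d,C]=-S_1,\qquad[d,P]=B-A.
$$

The operators $A,B,C,P,S_0,S_1$ commute in the graded sense. So $d+S_0+S_1$ annihilates $e^{C+(1-\rho)A+\rho B}\varphi$ for every $\rho$. It takes the product of this form with $P$ to its product with $B-A$, which is its derivative in $\rho$. Integration over $\rho$ gives (2). ∎

## 4. Theta Series with Values in the Deligne Complex

### 4.1. The theta kernel

Set

$$
\mathcal D^\bullet(X,\mathbb W)=\operatorname{cone}\big(F^nE^\bullet\oplus\overline F{}^nE^\bullet\to E^\bullet\big)[-1].
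$$

Let $\phi\in\mathcal S(V_{\mathbb A_f}^n)$ be $K$-invariant. Take the $\lambda$-component of $(\Phi',\Phi'',\Psi)$, tensor it with $\phi$, and sum over $V^n$ in the usual way. This gives a theta series

$$
\Theta(\phi)=\sum_{e\ge0}\Theta^e(\phi),
$$

where $\Theta^e(\phi)$ is a $(0,e)$-form on $\mathfrak H$ with values in $\mathcal E\otimes\mathcal D^{2n-e}(X,\mathbb W_\lambda)$.

Each $\phi$ lies in a finite dimensional $\Gamma$-stable space $\Sigma$ of $K$-invariant functions, on which $\Gamma$ acts unitarily through a finite quotient. Letting $\phi$ vary in $\Sigma$, we regard $\Theta$ as a form on $\mathcal A$ with an additional coefficient $\Sigma^*$.

The space $L$ has the holomorphic theta series

$$
\vartheta(\phi_L)=\sum_{x\in L^n}\phi_L(x)\,f_L(x_1\wedge\dots\wedge x_n)\,e^{\pi i\operatorname{tr}((x,x)\tau)},
$$

of weight $1+\frac12\dim L$. We rescale it by a constant so that (2) below holds as stated.

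**Proposition 4.1.** *The following hold without the assumption (2.2).*

1. *$d\Theta^0=0$ and $\bar\partial\Theta^e=\pm d\Theta^{e+1}$.*
2. *Restriction from the modular variety of $V\oplus L$ to that of $V$, followed by (2.3), takes $\Theta(\phi\otimes\phi_L)$ to $\vartheta(\phi_L)\Theta(\phi)$.*
3. *If $\lambda$ has exactly $n$ parts, then for each $\tau$ the class of $\Theta^0(\phi)(\tau)$ in $H^{2n}(X,\mathbb W_\lambda)_{\mathbb C}$ lies in the span of the images of the morphisms of motives $\mathbb Q(-n)\to H^{2n}(X,\mathbb W_\lambda)$.*

*Proof.* The first assertion is Proposition 3.2(2).

Restriction sets $\xi_\alpha=\bar\xi_\alpha=0$ for the indices that belong to $L$. The forms (3.1) then become those of $V$ multiplied by $e^{w_L\cdot z_L}$. The map (2.3) takes this factor to a constant multiple of $f_L(z_1\wedge\dots\wedge z_n)$. This is a harmonic polynomial whose theta series is $\vartheta$, which proves (2).

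In $\kappa$-degree zero, both $\Phi'$ and $\Phi''$ equal $e^{w\cdot z}\varphi$. Up to a constant, the $\lambda$-component of this is the form of Funke and Millson. By [FM, Thm. 1.1], the class of its theta series is a holomorphic cusp form. Its Fourier coefficients are the classes of the $\phi$-weighted sums of the codimension $n$ cycles $x^\perp$, equipped with the flat sections defined by $x$. These weighted cycles are combinations of Hecke translates of Shimura varieties of the groups $\mathrm{SO}(x^\perp)$, all defined over $\mathbb Q$ [Ku]. The sections are invariant under these groups. So the classes lie in the span of the images of motivic Gysin maps from $\mathbb Q(-n)$. ∎

### 4.2. The lift of a cusp form

Now assume (2.2) again. Then $\mathcal D^{j+1}(X,\mathbb W_\lambda)=E^j(X,\mathbb W_\lambda)$, so that $\Theta^q$ is a $p$-form on $X$. For a cuspidal harmonic $p$-form $\eta$ with values in $\mathbb W_\lambda^*$, set

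$$
\theta(\eta)=\int_{X(\mathbb C)}\Theta^q\wedge\eta.
$$

This is a $(0,q)$-form on $\mathcal A$ with values in $\mathcal E\otimes\Sigma^*$.

Let $N_r$ be the group of real symmetric $r\times r$ matrices. It acts on $\mathfrak H$ by translating the upper left block of $\tau$. Denote the average of a periodic form $\alpha$ over $N_r$ by $\alpha_r$.

**Proposition 4.2.** *The form $\theta=\theta(\eta)$ satisfies $\bar\partial\theta=0$ and $\bar\partial^*\theta=0$. There is $c>0$ such that*

$$
\theta=O(\varrho)\quad\text{and}\quad\theta-\theta_r=O(\varrho e^{-cy_r})\quad(1\le r\le n).
$$

*Proof.* Write $a=U\operatorname{diag}(y_j^{1/2})$. Over $h\in G(\mathbb R)$, the term of the theta series indexed by $x$ is $O(\varrho\,e^{-2b\|h^{-1}xa\|^2})$ for some $b>0$. The tuple $x$ runs through a lattice. The sum of $e^{-b\|h^{-1}xa\|^2}$ over this lattice is bounded by a power of $\|h\|$, uniformly on $\mathfrak S$. Since $\eta$ decreases rapidly, the first estimate follows.

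The terms of $\theta-\theta_r$ are those for which the Gram matrix of $x_1,\dots,x_r$ is non-zero. These Gram matrices lie in a lattice. So two of the first $r$ columns of $xU$, possibly equal, have inner product bounded away from zero. Hence $\|h^{-1}xa\|^2\gg y_r$ for every $h$. The second estimate follows.

On forms with values in $\mathcal E$, the Dolbeault Laplacian $\square$ is an affine function of the Casimir operator of $\mathfrak{sp}_{2n}$, and this function does not depend on the degree [OO]. In the Weil representation, that Casimir operator is an affine function of the Casimir operator of $\mathfrak g$, with coefficients that depend only on $m$ and $n$. By Kuga's lemma, the latter operator acts on $\eta$ as it does on $W_\lambda$.

Thus $\square\theta=b'\theta$, where $b'$ depends only on $m$, $n$ and $\lambda$. The same computation applies to a definite space of dimension $m$. There the theta series with harmonic coefficients of type $\lambda$ are holomorphic sections of $\mathcal E$, not all zero. So $b'=0$. Since $\theta$ is square integrable and the metric is complete, $\theta$ is closed and coclosed. ∎

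## 5. Injectivity of the Theta Lift

Let $\mathfrak r\subset\mathcal P$ be the span of the $2p$ quadratic $\mathrm{GL}_n$-invariants $\sum_az_{\alpha a}u_a$ and $\sum_az_{\alpha a}v_a$. For $\epsilon\in\Lambda^p\mathfrak p\otimes W_\lambda^*$, contraction gives an element

$$
\Psi(\epsilon)\in\mathcal P\otimes\Lambda^q(\kappa)\otimes S_\lambda(\mathbb C^n).
$$

**Lemma 5.1.** *Let $\epsilon_1\in\Lambda^p\mathfrak p$ be non-zero and of pure Hodge type. Let $\epsilon_2\in W_\lambda^*$ be an extreme weight vector for a compact Cartan subalgebra. Then $\Psi(\epsilon_1\otimes\epsilon_2)$ is homogeneous in $z$ and is non-zero modulo the ideal $(\mathfrak r)$.*

*Proof.* Let $(a,b)$ be the type of $\epsilon_1$. There are independent, mutually orthogonal, isotropic weight vectors $e_1,e_2,\dots$ of $V_{\mathbb C}$ with the following property. For any $c_1,c_2,\dots\in\mathbb C^n$, the operator

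$$
\prod_{k\ge1}\det\big(\partial_{e_\beta\otimes c_\gamma}\big)_{\beta,\gamma\le k}^{\lambda_k-\lambda_{k+1}}
\tag{5.2}
$$

in the variables $(w,s,t)$, evaluated at the origin, is $\epsilon_2$ tensored with a linear form on $S_\lambda(\mathbb C^n)$.

At most one of the $e_\beta$, say $e_{\beta_0}$, lies in the negative plane. By the symmetry in Proposition 3.2(3), we may suppose that it points in the $t$ direction. Set $\nu=\lambda_{\beta_0}$, or $\nu=0$ if there is no such vector. Then $\Psi(\epsilon_1\otimes\epsilon_2)$ has degree $p+|\lambda|-\nu$ in $z$.

Evaluate at the point where $z_{\alpha j}=\delta_{\alpha j}$ and where $u$ and $v$ are the $(n-1)$st and $n$th standard basis vectors. Since $n\ge p+2$, the elements of $\mathfrak r$ vanish there. Take $c_{\beta_0}$ to be the $n$th basis vector. Take the other $c_\gamma$ in $\mathbb C^p$, dual to the other $e_\beta$. Then (5.2) acts on $\Psi$ as $\partial_{t_n}^\nu$.

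Now $\partial_{t_n}\kappa(t,\chi)=B$ and $\nu\le n-1-a$. So the part of type $(a,b)$ of the result is a positive multiple of

$$
PA^{n-1-b}B^{n-1-a}\varphi.
$$

Consider its coefficient of $\xi_I\bar\xi_J$, where $I,J\subset\{1,\dots,p\}$. Let $I'$ and $J'$ be their complements in $\{1,\dots,n\}$. Up to a non-zero factor, the coefficient comes from $\sum_{i\in I',\,j\in J'}T_{ij}$, where

$$
T_{ij}=\kappa_{ij}\chi_i\bar\chi_j\prod_{j'\in J'-\{j\}}(\kappa_{n-1,j'}\bar\chi_{j'})\prod_{i'\in I'-\{i\}}(\kappa_{n,i'}\chi_{i'}).
$$

Unless $i=n-1$ or $j=n$, this contains $\kappa_{n-1,n}$ twice and vanishes. The factors in parentheses are even. So $T_{i,n}$ does not depend on $i$, and $T_{n-1,j}$ does not depend on $j$. Every surviving term therefore equals $T_{n-1,n}$. The coefficient is thus a non-zero multiple of

$$
\prod_{j\in J'}\kappa_{n-1,j}\prod_{i\in I'-\{n-1\}}\kappa_{n,i}.
$$

These monomials are non-zero, and they are distinct for distinct pairs $(I,J)$. So the contraction with $\epsilon_1$ is non-zero. ∎

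**Proposition 5.3.** *Let $\eta\ne0$ be a cuspidal harmonic form as in Definition 2.1. Suppose that, as a current, it has eigenvalue $(-1)^{n-1}$ under $\mathcal F_\infty$. Then $\theta(\eta)\ne0$ for some $\Sigma$.*

*Proof.* Regard $\eta$ as a bounded function on $G(\mathbb Q)\backslash G(\mathbb A)$ with values in $\Lambda^p\mathfrak p\otimes W_\lambda^*$. Choose $h_f\in G(\mathbb A_f)$ such that $\eta$ is not identically zero on $G(\mathbb R)h_f$. For $h\in G(\mathbb R)$ set $\psi(h)=\Psi(\eta(hh_f))$. By Proposition 3.2(3) and the assumption on the sign, the Schwartz function $h\cdot\psi(h)$ depends only on $hK_\infty$. Suppose that $\theta(\eta)=0$ for every $\Sigma$.

*Unfolding.* Let $x\in V^n$ be a tuple that spans $V$. The tuples with the same Gram matrix form a torsor under $\mathrm O(V)$, so the rational ones form two free $G(\mathbb Q)$-orbits. The corresponding $G(\mathbb A_f)$-orbits are closed and disjoint. Choose $\phi$ to be the characteristic function of $Kh_f^{-1}x$ on the first and zero on the second. The vanishing of the Fourier coefficient indexed by $(x,x)$ gives

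$$
\int_{G(\mathbb R)}\psi(h)(h^{-1}x)\,dh=0.
$$

By continuity this holds for all real $x$ of rank $m$, and so for almost all $x$.

In Cartan coordinates $a_1\ge a_2\ge0$, matrix coefficients of Gaussians are $O(e^{-n(a_1+a_2)})$, while the Haar density is $O(e^{p(a_1+a_2)})$. Since $n>p$, Fubini's theorem applies. It shows that

$$
\int_{G(\mathbb R)/K_\infty}h\cdot\psi(h)\,dh=0
\tag{5.4}
$$

when paired with any element of $\mathcal P$, and that these pairings converge absolutely.

*Projection to harmonics.* Let $\mathcal H\subset\mathcal P$ be the orthogonal complement of $(\mathfrak r)$. Since $n\ge m$, multiplication $\operatorname{Sym}\mathfrak r\otimes\mathcal H\to\mathcal P$ is bijective. An irreducible representation of $\mathrm{GL}_n$ occurs in $\mathcal H$ in at most one $z$-degree, namely the sum of the positive entries of its highest weight [KV].

Let $e$ be the largest $z$-degree that occurs in $\psi$. Project to the $\mathrm{GL}_n$-types that occur in $\mathcal H$ in degree $e$. This projection commutes with $G(\mathbb R)$. It takes $\psi$ to the harmonic part $\psi^\circ$ of its component of degree $e$. So $\psi^\circ$ also satisfies (5.4).

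The cohomology of a discrete series representation is carried by its lowest $K_\infty^0$-type [BW, II.5; VZ]. So $\eta$ takes values in a multiplicity free sum of $K_\infty^0$-types, each generated by a vector as in Lemma 5.1. By that lemma, on each of these types $\Psi$ is homogeneous in $z$ and injective modulo $(\mathfrak r)$. It follows that $\psi^\circ$ is not identically zero.

*Moments.* The group $G(\mathbb R)$ lies in the commutant $\mathrm U(p,2)$ of $\mathrm U(n)$. The raising operators of $\mathrm U(p,2)$ are the multiplications by elements of $\mathfrak r$, and its lowering operators annihilate $\mathcal H$. The Harish-Chandra decomposition identifies $G(\mathbb R)/K_\infty$ with a bounded domain in a real form of $\mathfrak r$. If $h_Z\in\exp\mathfrak p_{\mathbb R}$ corresponds to the point $Z$, then

$$
h_Z\cdot x=e^Z\,J(Z)x\qquad(x\in\mathcal H),
$$

where $J(Z)$ is a degree preserving automorphism of $\mathcal H$.

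The function $F(Z)=J(Z)\psi^\circ(h_Z)$ is continuous and takes values in a finite dimensional space. It is the harmonic part of $h_Z\cdot\psi^\circ(h_Z)$, so it is integrable for the invariant measure. Since $\mathcal P=\operatorname{Sym}\mathfrak r\otimes\mathcal H$, equation (5.4) says that all polynomial moments of $F$ vanish. The Stone–Weierstrass theorem gives $F=0$. This contradicts $\psi^\circ\ne0$. ∎

## 6. The Theta Lift at the Boundary

A non-zero square integrable harmonic form has no square integrable primitive. We need more, since our primitives will have cusp forms in their denominators.

**Proposition 6.1.** *If $\theta=\theta(\eta)$ is non-zero, then there is $c>0$ such that $\theta$ is not equal to $\bar\partial\beta$ for any smooth form $\beta$ on $\mathcal A$ with $\beta=O(e^{cy_1})$.*

*Proof.* Let $\mathcal G$ be the Serre dual of $\mathcal E\otimes\Sigma^*$. It has weight $\det^{n+1-m/2}\otimes S_\lambda^*$. Consider continuous $\mathcal G$-valued forms $\alpha$ of type $(0,\dim\mathcal A-q)$ that are $\bar\partial$-closed as currents. Say that $\alpha$ satisfies $(*_r)$ if, for some $c>0$,

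$$
\alpha=O(\varrho e^{-cy_{r+1}})\quad\text{and}\quad
\alpha-\alpha_k=O(\varrho e^{-cy_k})\quad(1\le k\le r).
$$

By Proposition 4.2, the conjugate Hodge star $\bar*\theta$ satisfies $(*_n)$. We show that a form that satisfies $(*_r)$, with $r\ge1$, can be made to satisfy $(*_{r-1})$ by subtracting $\bar\partial$ of a form that is $O(\varrho)$.

*A primitive of $\alpha_r$.* Write

$$
\tau=\begin{pmatrix}\tau_1&\tau_3\\{}^t\tau_3&\tau_2\end{pmatrix},\qquad
Y_j=\operatorname{Im}\tau_j,\qquad Y'=Y_1-Y_3Y_2^{-1}\,{}^tY_3,
$$

where $\tau_1$ has size $r$. In the standard trivialization of $\mathcal G$, an $N_r$-invariant form is a combination of products of $\bar\partial Y'$, $d\bar\tau_3$ and $d\bar\tau_2$. Its coefficients are functions of $(Y',\tau_3,\tau_2)$.

For $\rho\ge1$ let $\Lambda_\rho$ be the map $Y'\mapsto\rho Y'$. It multiplies $y_1,\dots,y_r$ by $\rho$, fixes the other Siegel coordinates, and maps $\mathfrak S$ into itself. Let $\Lambda_\rho^*$ act on $N_r$-invariant forms by substituting $\rho Y'$ for $Y'$, both in the coefficients and in $\bar\partial Y'$. This operator commutes with $\bar\partial$, and

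$$
\rho\,\frac{d}{d\rho}\Lambda_\rho^*=\Lambda_\rho^*(\bar\partial\iota+\iota\bar\partial).
$$

Here $\iota$ is the contraction that takes $\bar\partial Y'$ to $Y'$ and annihilates $d\bar\tau_2$ and $d\bar\tau_3$. It is bounded.

The entries of $\bar\partial Y'$, of $d\bar\tau_3-Y_3Y_2^{-1}d\bar\tau_2$, and of $d\bar\tau_2$ span mutually orthogonal subbundles. In passing from $\tau$ to $\Lambda_\rho\tau$, their norms are multiplied by $\rho$, $\rho^{1/2}$ and $1$ respectively. Norms in $\mathcal G$ are multiplied by at least $\rho^{r(n+1-m/2-\lambda_1)/2}$, and $\varrho$ is multiplied by $\rho^{rm/4}$. Therefore

$$
\Lambda_\rho^*\alpha_r=O\big(\rho^{-r(n+1-m-\lambda_1)/2}\varrho e^{-cy_{r+1}}\big).
$$

By (2.2), the exponent of $\rho$ is negative. So

$$
\gamma=-\int_1^\infty\iota\Lambda_\rho^*\alpha_r\,\frac{d\rho}\rho
$$

converges, is $O(\varrho e^{-cy_{r+1}})$, and satisfies $\bar\partial\gamma=\alpha_r$.

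Let $\Gamma_r\subset\Gamma$ be the parabolic subgroup that normalizes $N_r$. It acts linearly on $Y'$. Its action on $(\tau_3,\tau_2)$ and its factors of automorphy do not involve $\tau_1$. So $\gamma$ is invariant under $\Gamma_r$ as well as under $N_r$.

*Cutting off.* Take the characteristic function of $\Gamma_r\cdot\{\tau\in\mathfrak S:y_r>Ty_{r+1}\}$ and smooth it with an invariant kernel of compact support. The resulting function $\nu$ is invariant under $\Gamma_r$ and $N_r$, and $\nu$ and $d\nu$ are bounded. It equals 1 on the part of $\mathfrak S$ where $y_r/y_{r+1}$ is sufficiently large. By reduction theory, if $T$ is large then the translates of $\nu$ by elements outside $\Gamma_r$ vanish on $\mathfrak S$.

Subtract from $\alpha$ the sum over $\Gamma_r\backslash\Gamma$ of the translates of $\bar\partial(\nu\gamma)$. On $\mathfrak S$ the result is

$$
\alpha'=\alpha-\nu\alpha_r-\bar\partial\nu\wedge\gamma.
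$$

The correction is $N_r$-invariant, so $\alpha'-\alpha'_k=\alpha-\alpha_k$ for $k\le r$. Where $y_r/y_{r+1}$ is large, $\alpha'=\alpha-\alpha_r=O(\varrho e^{-cy_r})$. Elsewhere $y_r=O(y_{r+1})$, and the same bound holds with a smaller $c$. So $\alpha'$ satisfies $(*_{r-1})$.

*Conclusion.* After $n$ steps we have a closed form $\alpha=O(\varrho e^{-2cy_1})$, for some $c>0$. It differs from $\bar*\theta$ by $\bar\partial$ of a form that is $O(\varrho)$. On a complete orbifold, Stokes' theorem holds for integrable forms with integrable derivative. So if $\theta=\bar\partial\beta$ with $\beta=O(e^{cy_1})$, then

$$
\|\theta\|^2=\int_{\mathcal A}\theta\wedge\bar*\theta=\int_{\mathcal A}\theta\wedge\alpha=\int_{\mathcal A}\bar\partial(\beta\wedge\alpha)=0.
$$

This contradicts $\theta\neq0$. ∎

# Part 2. Extensions of Modular Motives

## 7. A Cube of Modular Varieties

### 7.1. The extensions

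Let $I=\{1,\dots,q+1\}$, so that $|I|=2n-p$. For $J\subset I$ set

$$
V_J=V\oplus L^J,\qquad\lambda_J=\lambda+|J|\cdot(1^n).
$$

Choose a neat level for $\mathrm{SO}(V_I)$ and give each $\mathrm{SO}(V_J)$ the induced level. Denote the modular varieties by $X_J$ and the local systems of weight $\lambda_J$ by $\mathbb W_J$. We may shrink $K$, and so suppose that $X_\emptyset=X$.

For $j\in J$, restriction followed by (2.3) defines

$$
\delta_j:E^\bullet(X_J,\mathbb W_J)\to E^\bullet(X_{J-j},\mathbb W_{J-j}).
$$

These maps commute, so the sum $\bigoplus_JE^\bullet(X_J,\mathbb W_J)[|J|]$ is a complex. Its cohomology in degree $p$ is the complex realization of a motive $H$.

By Proposition 2.4, the terms with $J\ne\emptyset$ have no cohomology below degree $2n$. So the quotient by the term $J=\emptyset$ has no cohomology below degree $p$, and its cohomology in degree $p$ is

$$
H'=\bigcap_{j\in I}\ker\big(\delta_j:H^{2n}(X_I,\mathbb W_I)\to H^{2n}(X_{I-j},\mathbb W_{I-j})\big).
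$$

This gives an exact sequence of motives

$$
0\to H^p(X,\mathbb W_\lambda)\to H\to H'\to H^{p+1}(X,\mathbb W_\lambda).
$$

Set $Z=\operatorname{Hom}_{\mathsf{MM}}(\mathbb Q(-n),H')$. The last term of the sequence has $F^n=0$, so it receives no non-zero map from $\mathbb Q(-n)$. Pulling back therefore defines

$$
Z\longrightarrow\operatorname{Ext}^1_{\mathsf{MM}}\big(\mathbb Q(-n),H^p(X,\mathbb W_\lambda)\big).
\tag{7.1}
$$

Denote the composite of (7.1) with the regulator by $\operatorname{reg}$.

### 7.2. Currents that annihilate the regulators

Write $\mathcal D_J=\mathcal D^\bullet(X_J,\mathbb W_J)$. Suppose that $J\ne\emptyset$. By Proposition 2.4 and its complex conjugate, $\mathcal D_J$ has no cohomology below degree $2n$, and $H^{2n}(\mathcal D_J)$ injects into $H^{2n}(X_J,\mathbb W_J)_{\mathbb C}$.

Define a subcomplex $\mathcal T_J$ of $\mathcal D_J$. It equals $\mathcal D_J$ in degrees $<2n$ and vanishes in degrees $>2n$. In degree $2n$ it consists of the cocycles whose class lies in the span of the images of morphisms of motives from $\mathbb Q(-n)$. Set $\mathcal T_\emptyset=\mathcal D_\emptyset$. These are complexes of Fréchet spaces, and they are preserved by the $\delta_j$.

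**Lemma 7.2.** *Let $\eta_c$ be a closed, compactly supported $p$-form on $X$ with values in $\mathbb W_\lambda^*$ that annihilates $\operatorname{reg}Z$. Then there are continuous linear forms $g_J$ on $\mathcal T_J^{p+1+|J|}$ such that $g_\emptyset$ is integration against $\eta_c$ and*

$$
g_J\circ d=\sum_{j\in J}\pm\,g_{J-j}\circ\delta_j\quad\text{on }\mathcal T_J^{p+|J|}.
$$

Note that $g_I=0$, since $p+1+|I|>2n$.

*Proof.* Let $\mathcal T=\bigoplus_J\mathcal T_J[|J|]$ be the total complex. By the remarks above, $H^p(\mathcal T/\mathcal T_\emptyset)$ injects into $Z\otimes\mathbb C$.

Given an element of $Z$, represent its lifts $e'\in F^nH_{\mathbb C}$ and $e''\in\overline F{}^nH_{\mathbb C}$ by cocycles in $F^n$ and $\overline F{}^n$. Their difference is the sum of a closed $p$-form $\omega$ on $X$, which represents the regulator, and the coboundary of a cochain $b$. The triple $(e',e'',\pm b)$ lies in $\mathcal T^p$, and its coboundary is $\pm\omega$.

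It follows that $H^p(\mathcal T/\mathcal T_\emptyset)=Z\otimes\mathbb C$ and that the connecting map to $H^{p+1}(\mathcal T_\emptyset)$ is $\pm\operatorname{reg}$. So $\eta_c$ annihilates $\mathcal T_\emptyset^{p+1}\cap d\mathcal T^p$. It therefore extends to a linear form on $\mathcal T_\emptyset^{p+1}+d\mathcal T^p$ that vanishes on the second summand.

This subspace is closed in $\mathcal T^{p+1}$, because $\mathcal T/\mathcal T_\emptyset$ has finite dimensional cohomology. The linear form is continuous by the open mapping theorem. Extend it to $\mathcal T^{p+1}$ by the Hahn–Banach theorem and let the $g_J$ be its components. ∎

## 8. Surjectivity of the Regulator

We are going to divide by $\vartheta$, which is a cusp form. The next lemma says that its decay can be made as slow as we wish.

**Lemma 8.1.** *For every $\varepsilon>0$ there is $\phi_L$ such that $|\vartheta(\phi_L)|\gg e^{-\varepsilon y_1}$ on $\mathfrak S$.*

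*Proof.* For $x\in L^n$ set $Y[x]=\operatorname{tr}((x,x)Y)=\sum_ay_a|(xU)_a|^2$. Choose $x^0\in L^n$ with $f_L(x^0_1\wedge\dots\wedge x^0_n)\ne0$, so small that $\pi Y[x^0]\le\varepsilon y_1$ on $\mathfrak S$. Fix a lattice $L_{\mathbb Z}$ in $L$.

Let $x\in L_{\mathbb Z}^n$ be non-zero, with first non-zero entry $x_a$. For a positive integer $k$, the first $a-1$ terms of $Y[x^0+kx]$ and of $Y[x^0]$ agree. The remaining terms of $Y[x^0]$ are $O(y_a)$, and so are $O(Y[x])$. Hence, for large $k$,

$$
Y[x^0+kx]-Y[x^0]\ge\tfrac12k^2Y[x]\gg k^2\|x\|^2,
$$

uniformly in $x$ and $\tau\in\mathfrak S$.

Take $\phi_L$ to be the characteristic function of the closure of $x^0+kL_{\mathbb Z}^n$. When $k$ is large, the term of $\vartheta(\phi_L)$ indexed by $x^0$ is at least twice the sum of the absolute values of all the others. ∎

Let $\Sigma_L$ be the span of the $\Gamma$-translates of this $\phi_L$. Then $\vartheta$ is a nowhere vanishing holomorphic section of a hermitian bundle on $\mathcal A$ with fibre $\Sigma_L^*$. The smooth section $\sigma=\overline\vartheta/|\vartheta|^2$ of the dual bundle satisfies

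$$
\langle\vartheta,\sigma\rangle=1,\qquad\langle\vartheta,\bar\partial\sigma\rangle=0,\qquad
|\sigma|+|\bar\partial\sigma|=O(e^{3\varepsilon y_1}).
\tag{8.2}
$$

**Theorem 8.3.** *Let $V$ be a quadratic space over $\mathbb Q$ of signature $(p,2)$, where $p\ge1$, and let $\lambda$ be a partition with at most $(p+2)/2$ parts. Let $M$ be a tempered cuspidal quotient of $H^p(X,\mathbb W_\lambda)$. For every $n\ge p+2+\lambda_1$, the regulator*

$$
\operatorname{Ext}^1_{\mathsf{MM}}(\mathbb Q,M(n))\otimes\mathbb R\longrightarrow
\operatorname{Ext}^1_{\mathsf{MHS}_{\mathbb R}}(\mathbb R,M(n))^{\overline{\mathcal F}_\infty}
$$

*is surjective.*

*Proof.* Suppose not. Then some non-zero linear form on $M^{(n)}$ annihilates all regulators. Extend it by zero on the other eigenspace of $\mathcal F_\infty$ and represent it by a form $\eta$ as in Proposition 5.3.

We make the following choices, in order.

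- Choose $\Sigma$ such that $\theta=\theta(\eta)\ne0$.
- Take $c$ from Proposition 6.1.
- Choose $\varepsilon>0$ with $3q\varepsilon<c$, and then $\Sigma_L$ as above.
- Choose a neat level for $\mathrm{SO}(V_I)$ that fixes $\Sigma\otimes\Sigma_L^{\otimes I}$ and whose intersection with $G(\mathbb A_f)$ lies in $K$.

Form the cube of Section 7 at this level. The extensions (7.1) push out to $M$, so $\eta$ annihilates $\operatorname{reg}Z$.

The inclusion of compactly supported forms into rapidly decreasing forms is a quasi-isomorphism [Bo, Thm. 5.2]. So $\eta=\eta_c+d\eta'$, with $\eta_c$ compactly supported and $\eta'$ rapidly decreasing. Let $g_J$ be the linear forms that Lemma 7.2 attaches to $\eta_c$.

Let $\Theta_J$ be the theta kernel of $(V_J,\lambda_J)$. By Proposition 4.1(3), it takes values in $\mathcal T_J$. Set

$$
\theta_J=g_J\big(\Theta_J^{q-|J|}\big),\qquad\theta_I=0.
$$

This is a smooth form of polynomial growth on $\mathcal A$, of type $(0,q-|J|)$. It has one argument in $\Sigma$, and one argument in $\Sigma_L$ for each $j\in J$. Parts (1) and (2) of Proposition 4.1 and Lemma 7.2 give

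$$
\bar\partial\theta_J=\sum_{j\in J}\pm\,\vartheta_j\,\theta_{J-j}\qquad(\emptyset\ne J\subset I),
\tag{8.4}
$$

where $\vartheta_j$ is $\vartheta$ applied to the $j$th argument. Proposition 4.1(1) also gives

$$
\theta-\theta_\emptyset=\pm\,\bar\partial\int_{X(\mathbb C)}\Theta^{q-1}\wedge\eta',
\tag{8.5}
$$

and the integral has polynomial growth.

Substitute $\sigma$ and $\bar\partial\sigma$ for the arguments in $\Sigma_L$. For $1\le k\le q$ set

$$
\beta_k=\theta_{\{1,\dots,k\}}(\bar\partial\sigma,\dots,\bar\partial\sigma,\sigma),\qquad
\gamma_k=\theta_{\{1,\dots,k\}}(\bar\partial\sigma,\dots,\bar\partial\sigma),
$$

and set $\gamma_0=\theta_\emptyset$. By (8.2), when (8.4) is evaluated on $(\bar\partial\sigma,\dots,\bar\partial\sigma,\sigma)$, only the term that belongs to the last argument survives. Hence

$$
\bar\partial\beta_k=\pm\gamma_{k-1}\pm\gamma_k.
$$

The same evaluation for $J=I$ gives $\gamma_q=0$. So $\theta_\emptyset=\bar\partial\sum_k\pm\beta_k$.

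Each $\beta_k$ is bounded by $e^{3q\varepsilon y_1}$ times a power of $y_1$. Together with (8.5), this shows that $\theta$ has a smooth primitive that is $O(e^{cy_1})$. This contradicts Proposition 6.1. ∎

*Remark 8.6.* The proof shows that the extensions (7.1), taken over all levels, already suffice. To obtain the statement in the introduction, replace $M$ by $M(-\lambda_1)$ and set $d=n+\lambda_1$.

## 9. Tensor Products of Motives of Cusp Forms

For a newform $f$ of weight $k\ge2$, let $K_f$ be its field of coefficients. Let $M_f$ be its motive [Sc], taken with rational coefficients as in [H1]. It is a summand of $H^1(Y(N),S^{k-2}\mathbb H)$ of rank $2[K_f:\mathbb Q]$. Here $\mathbb H$ is the weight 1 variation of the universal elliptic curve.

**Corollary 9.1.** *Let $f$ and $g$ be newforms with trivial character, of any levels and of weights $k_1,k_2\ge2$. For every $d\ge k_1+k_2$, the regulator (1.1) is surjective for $M_f\otimes M_g$ and for each of its direct summands. In particular,*

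$$
\dim_{\mathbb Q}\operatorname{Ext}^1_{\mathsf{MM}}\big(\mathbb Q,M_f\otimes M_g(d)\big)\ \ge\ 2\,[K_f:\mathbb Q]\,[K_g:\mathbb Q]
=\operatorname*{ord}_{s=k_1+k_2-1-d}L(M_f\otimes M_g,s).
$$

*Proof.* Take $V$ to be the space of $2\times2$ matrices with the determinant form. Then $\mathrm{GSpin}(V)$ is the group of pairs of invertible matrices with equal determinant. The local system of $V$ is $\mathbb H\boxtimes\mathbb H(1)$. Set

$$
\lambda=\Big(\frac{k_1+k_2}2-2,\ \frac{|k_1-k_2|}2\Big).
$$

Then $S^{k_1-2}\mathbb H\boxtimes S^{k_2-2}\mathbb H(\lambda_1)$ is a summand of $\mathbb W_\lambda$.

Let $N\ge3$ be divisible by both levels. The surface $Y(N)\times_{\mathbb Q}Y(N)$ is a finite disjoint union of copies of the fibre product of $Y(N)$ with itself over $\mathbb Q(\mu_N)$. This fibre product is a Shimura variety for $\mathrm{GSpin}(V)$. Its quotient by the diagonal scalars is a Shimura variety $X$ for $\mathrm{SO}(V)$.

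Since $f$ and $g$ have trivial character, their classes descend to $X$. So $M_f\otimes M_g(\lambda_1)$ is a summand of a finite sum of copies of the cuspidal part of $H^2(X,\mathbb W_\lambda)$. That part is split off by Hecke operators. It is tempered, because cohomological cusp forms on $\mathrm{GL}_2$ lie in the discrete series.

Surjectivity of the regulator passes to direct sums and to summands. Now apply Theorem 8.3 with $n=d-\lambda_1\ge4+\lambda_1$.

Each eigenspace of $\mathcal F_\infty$ on $M_f\otimes M_g$ has half the total dimension, which gives the inequality. The order of vanishing follows from the functional equation. ∎

**Example 9.2.** Let $E$ and $E'$ be elliptic curves over $\mathbb Q$ and let $d\ge4$. There are two extensions of $\mathbb Q$ by $H^1(E)\otimes H^1(E')(d)$ with independent regulators. For $\operatorname{Sym}^2M_\Delta(d)$ with $d\ge24$, the corollary gives two such extensions when $d$ is odd and one when $d$ is even. In each case this is the number that Beilinson predicts.

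*Remark 9.3.* Other choices of $V$ give other familiar motives. Isotropic spaces of signature $(2,2)$ and non-square discriminant give the Asai motives of Hilbert cusp forms over real quadratic fields. The split space of signature $(3,2)$ gives the spin motives of genus 2 Siegel eigenforms of general type. In both cases the forms have cohomological weight and trivial central character.
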